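\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\LL}{\mathcal L}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremno}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

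\title{The Bernstein inequality for affine Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp analogue of Bernstein's inequality for arbitrary smooth modules over an affine Kac--Moody algebra. Each such module has a dimension, measured relative to the vacuum module. We show that the vacuum module is irreducible exactly when no nonzero module has negative dimension, and that in this case a module with an irregular type has dimension at least half of its adjoint conductor. At irrational level we also bound the cohomology of a congruence subalgebra uniformly on all modules integrable for it. As a consequence, on modules of bounded depth the derived category needs no renormalization.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes two finiteness theorems for smooth modules, with arbitrary ramification, over the affine algebra $\hat\g$ of a complex simple Lie algebra $\g$. Both statements fail at the critical level because of the Feigin--Frenkel center, so we begin there. We write $k$ for the level, $V^k$ for the vacuum module and $\fk_n=t^n\g[[t]]$. A module is \emph{smooth} if each vector is killed by some $\fk_n$.

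\begin{theoremno}[Feigin--Frenkel \cite{FF}]
At $k=-h^\vee$ the center of the completed enveloping algebra of $\hat\g$ is the algebra of functions on opers on the punctured disk for the Langlands dual Lie algebra.
\end{theoremno}

Casarin and Maffei \cite{CM} extended this isomorphism to families of colliding points. Its importance comes from the category of all smooth modules, which is the basic example in the local geometric Langlands program \cite{FG1}. The center has two effects on that category. Dividing the vacuum module by more and more central elements produces smaller and smaller modules. Moreover $H^i(\fk_1,V^{-h^\vee})\neq0$ for all $i$ \cite{FT}. Unbounded cohomology of this kind is why one works with a renormalized derived category \cite{FG2}.

We show that neither phenomenon occurs at irrational level, for any smooth module, and we find exactly the levels at which no module is smaller than the vacuum.

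\subsection*{Dimension}
Let $M$ be generated by a finite dimensional subspace killed by $\fk_n$, with $n\geq1$. Give $Xt^j$ the weight $n-j$, filter $M$ by weight, and let $H_M(q)$ be the Hilbert series of $\gr M$. For the vacuum module this series is $\prod_{j>n}(1-q^j)^{-\dim\g}$. We will see that as $q\to1^-$
\[
H_M(q)/H_{V^k}(q)\asymp(1-q)^{-d(M)}
\]
for an integer $d(M)$, unless the ratio decays faster than every power, in which case $d(M)=-\infty$. This number does not depend on the choices. Weyl modules have dimension $0$, and Verma modules have dimension equal to the number of positive roots. The module $\mathbb V_n$ induced from the trivial character of $\fk_n$ has dimension $n\dim\g$. For an arbitrary smooth module, $d(M)$ is the supremum over finitely generated submodules.

An \emph{irregular type} is a polar part $\chi=\sum_{j>0}\chi_jt^{-j}$, with rational exponents and commuting semisimple coefficients. Vectors of type $\chi$ are introduced in Definition \ref{def:datum}. The \emph{conductor} of $\chi$ is the sum over roots
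\[
a(\chi)=\sum_{\alpha(\chi)\neq0}\bigl(1+\ord\alpha(\chi)\bigr),
\]
where $\ord$ is the order of the pole. Our main results are the following.

\begin{theorem}\label{thm:A}
The module $V^k$ is irreducible if and only if $d(M)\geq0$ for every nonzero smooth module $M$ of level $k$. When these conditions hold:
\begin{enumerate}
\item every finitely generated smooth module with $d(M)=0$ has finite length;
\item if $M$ contains a vector of type $\chi$, then $d(M)\geq a(\chi)/2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
Let $k\notin\Q$ and $n\geq1$. Let $\mathcal A_n$ be the category of smooth modules of level $k$ on which $\fk_n$ acts locally nilpotently. There is a constant $C$, depending only on $\g$ and $n$, such that
\[
H^i(\fk_n,M)=0\qquad\text{for all }i>C\text{ and all }M\in\mathcal A_n.
\]
Consequently $\mathbb V_n$ is a compact generator of the ordinary unbounded derived category $D(\mathcal A_n)$.
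\end{theorem}

Thus renormalizing $D(\mathcal A_n)$, so as to make $\mathbb V_n$ a compact generator, changes nothing. The hypothesis of Theorem \ref{thm:A} holds at all irrational levels and at all rational levels below the critical one. We do not determine at which rational levels Theorem \ref{thm:B} holds, and we prove nothing about critical modules with a fixed central character.

The model for Theorem \ref{thm:A} is Bernstein's inequality for the Weyl algebra \cite{Be}; see \cite{Lo} for quantizations of finite dimensional Poisson varieties. For affine algebras, the closest result we know is that of Arakawa, Jiang and Moreau \cite{AJM}: $V^k$ is simple if and only if its simple quotient has associated variety $\g^*$. That result concerns a single module. The characters of non-critical highest weight modules are known \cite{KT}, and families of simple smooth modules are constructed in \cite{FGXZ}, but we know of no earlier lower bound valid for all smooth modules. The quantity $a(\chi)/2$ parallels the exponent in the formal degree formula of \cite{HII}. Theorem \ref{thm:B} is a quantum counterpart of Raskin's compact generation theorem for sheaves on connections with a bounded pole \cite{Ra}.

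Both theorems are proved by reduction to graded modules over twisted Levi subalgebras. The lattices and the induction are borrowed from the theory of types for $p$-adic groups \cite{MP,Yu,Kim,Fi}. For loop groups the first step of that theory is due to Yang \cite{Ya}, and for connections see \cite{BV,BS}. A smooth module need not contain the eigenvectors that this induction requires. We create them by localization, which does not increase the dimension. The graded case is then settled by counting coinvariants on $\mathbb P^1$, in the spirit of Nahm's bound for fusion products \cite{Na}.

\subsection*{Description of the work}
Section \ref{sec:rec} fixes notation and states the results we quote. Section \ref{sec:dim} defines the dimension and shows that it is independent of the grading of the loop algebra. Section \ref{sec:loc} deals with localization. Section \ref{sec:zero} proves both theorems for graded modules, and Section \ref{sec:gen} reduces the general case to that one.

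\section{Recollections}\label{sec:rec}

Throughout, $G$ is the adjoint group of $\g$ and $W$ is its Weyl group. The invariant form $(\,,)$ on $\g$ gives long roots square length $2$.

\subsection{Twisted loop algebras}\label{ssec:twisted}
Let $\fl$ be a reductive Lie algebra with a nondegenerate invariant form, and let $\kappa$ be a symmetric invariant form, called the level. Let $\theta$ be an automorphism of finite order preserving both forms. For $j\in\Q$ let $\fl_j$ be the $e^{2\pi ij}$-eigenspace of $\theta$, and put $\LL_j=\fl_jt^j$. The loop algebra $\LL=\LL(\fl,\theta)$ consists of the series with finitely many terms of negative degree.

A \emph{module} is a vector space with a linear action of $\LL$ such that
\begin{equation}\label{eq:comm}
[Xt^i,Yt^j]=[X,Y]t^{i+j}+i\,\delta_{i+j,0}\,\kappa(X,Y),
\end{equation}
and such that each vector is killed by $\LL_{\geq j}$ for $j\gg0$. Cohomology of open subalgebras of $\LL_{\geq0}$ is continuous cohomology. It commutes with filtered colimits of modules.

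Let $\lambda\in\fl_0$ be semisimple with rational eigenvalues, and put $\theta_\lambda=\theta\exp(2\pi i\ad\lambda)$. For $[\lambda,X]=cX$ the formula
\[
Xt^j\longmapsto Xt^{j+c}+\delta_{j,0}\,\kappa(\lambda,X)
\]
respects \eqref{eq:comm}. It therefore identifies modules for $\theta$ with modules for $\theta_\lambda$. We call this the \emph{shift} by $\lambda$. In particular, for $\fl=\g$, $\kappa=k(\,,)$ and $\theta\in G$, a shift identifies $\LL$-modules with smooth $\hat\g$-modules of level $k$.

\subsection{Vacuum modules}
Let $r^\vee$ be the lacing number of $\g$. By Gorelik and Kac \cite{GK}, $V^k$ is reducible if and only if $r^\vee(k+h^\vee)$ is a nonnegative rational number that is not of the form $1/m$ with $m$ a positive integer. For a Levi subalgebra $\fl\subset\g$ with Killing form $\mathrm{Kil}_\fl$, put
\[
\kappa_\fl=(k+h^\vee)(\,,)|_\fl-\tfrac12\mathrm{Kil}_\fl .
\]

\begin{lemma}\label{lem:levi}
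If $V^k$ is irreducible, so is the vacuum module of $\fl$ at level $\kappa_\fl$.
\end{lemma}
\begin{proof}
Put $c=k+h^\vee\neq0$. The center of $\fl$ contributes a Fock module for a nondegenerate form. For a simple factor of $\fl$, the number in the Gorelik--Kac criterion is $c$ if all its roots are long in $\g$, and $r^\vee c$ otherwise. If $r^\vee c\notin\Q_{\geq0}$ then $c\notin\Q_{\geq0}$. If $r^\vee c=1/m$ then $c=1/(r^\vee m)$.
\end{proof}

\subsection{Results on highest weights}\label{ssec:facts}
Let $\mathfrak r$ be a reductive Lie algebra with abstract Cartan algebra $\fh$. We use the following three results.
\begin{enumerate}
\item[(R1)] For a simple $\mathfrak r$-module $E$ there is a Borel subalgebra, with nilradical $\fn$, such that $E/\fn E\neq0$ \cite{BB2}. As $E$ has a central character, $\fh$ acts on $E/\fn E$ through a finite dimensional algebra. So some nonzero functional on $E$ is an eigenvector for the Borel subalgebra.
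\item[(R2)] Let $\fn^0$ be the bundle of nilradicals on the flag variety of $\mathfrak r$. The sheaf $(\mathcal O\otimes U\mathfrak r)/\fn^0(\mathcal O\otimes U\mathfrak r)$ has no higher cohomology. Its global sections are $\Sym\fh\otimes_{Z(\mathfrak r)}U\mathfrak r$, a nonzero free right $U\mathfrak r$-module \cite{BB1,Mi}.
\item[(R3)] For an affine Kac--Moody algebra, twisted or not, at non-critical level, the simple subquotients of the Verma module $M(\mu)$ have highest weights in the dot-orbit of $\mu$ under its integral Weyl group \cite{KK,DGK}. At irrational level this group contains no nontrivial translation, so it embeds in the finite Weyl group.
\end{enumerate}

\section{The dimension of a smooth module}\label{sec:dim}

We describe the dimension in two ways: by Hilbert series, and by sets of operators that act freely. The second description does not involve a filtration, and this will let us change $\theta$. All estimates are for $q\to1^-$.

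\subsection{Hilbert series}

\begin{lemma}\label{lem:comm}
Let $S$ be a polynomial ring in countably many variables with positive weights in $\frac1N\Z$, having $O(p)$ variables of weight at most $p$. Let $E\neq0$ be a graded $S$-module with homogeneous generators $u_1,\dots,u_m$, whose annihilator has height $h\leq\infty$.
\begin{enumerate}
\item For every finite $p\leq h$ the annihilator contains a homogeneous regular sequence of length $p$, and $H_E=O\bigl((1-q)^pH_S\bigr)$.
\item If $h<\infty$, there are an index $a$ and a set $B$ of all but $h$ of the variables such that $\C[B]u_a$ is free over $\C[B]$. Hence $H_E\asymp(1-q)^hH_S$.
\end{enumerate}
\end{lemma}
\begin{proof}
A regular sequence of length $i<h$ involves finitely many variables. Its ideal has finitely many associated primes, all of height $i$, so prime avoidance extends the sequence inside the annihilator. The quotient of $S$ by a regular sequence $f_1,\dots,f_p$ has series $H_S\prod(1-q^{\deg f_i})$. This gives (1).

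For (2), take a prime of height $h$ containing the annihilator. It contains the annihilator of some $u_a$. Having finite height, it is extended from a polynomial ring $S'$ in finitely many of the variables. Among those variables choose a transcendence basis of the corresponding quotient of $S'$, and add all the variables not in $S'$.
\end{proof}

Fix a rational $r>0$, give $\LL_j$ the weight $r-j$, and put $S=\Sym(\LL/\LL_{\geq r})$. A \emph{filtration} of a module $M$ is an exhaustive increasing family of finite dimensional subspaces $M_p$, indexed by some $\frac1N\Z$ and zero for $p\ll0$, such that $\LL_{\geq j}M_p\subset M_{p+r-j}$. We write $H_M$ for the Hilbert series of $\gr M$.

Suppose that $M$ is generated by a finite dimensional subspace killed by $\LL_{\geq r}$. The corresponding \emph{good} filtration has $M_p$ spanned by the products of weight at most $p$ applied to this subspace. A commutator lowers the weight by at least $r$. So, by the PBW theorem, this is a filtration and $\gr M$ is a finitely generated $S$-module.

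\subsection{Free sets}
Fix a homogeneous basis of $\bigoplus_j\LL_j$ and let $j_b$ be the degree of a basis vector $b$. We consider subsets $B$ of the basis containing all $b$ with $j_b\ll0$ and none with $j_b\gg0$. Let $\eta(x)$ be $1,\frac12,0$ for $x<0$, $x=0$, $x>0$ respectively, and put
\[
\iota(B)=\tfrac12\dim\fl+\sum_b\bigl(\mathbf 1_B(b)-\eta(j_b)\bigr),\qquad \iota_r=\iota(\{b:j_b<r\}).
\]

\begin{definition}
The set $B$ is \emph{free} for $v\in M$ if, for some total order on $B$, the ordered monomials in $B$ applied to $v$ are linearly independent. The \emph{dimension} $d(M)$ is the supremum of $\iota(B)$ over the sets that are free for some vector. It is $-\infty$ if there are none.
\end{definition}

Clearly $d$ does not increase on passing to a subquotient, and $d(M)$ is the supremum of the dimensions of the cyclic submodules.

\begin{proposition}\label{prop:dim}
Let $M\neq0$ have a filtration.
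\begin{enumerate}
\item If $B$ is free for $v\in M_{p_0}$, then $j_b<r$ for all $b\in B$, and
\[
H_M\geq q^{p_0}H_S\prod_{b\notin B,\ j_b<r}(1-q^{r-j_b}).
\]
In particular $H_M=O\bigl((1-q)^pH_S\bigr)$ implies $d(M)\leq\iota_r-p$.
\item If the filtration is good and the annihilator of $\gr M$ has height $h$, then $d(M)=\iota_r-h$. If $h<\infty$, this value is attained by a set $B$ whose monomials are independent on the class of a generator in $\gr M$.
\end{enumerate}
\end{proposition}
\begin{proof}
An element of weight at most $0$ preserves the finite dimensional space $M_{p_0}$, so it cannot belong to $B$. The dimension of $M_{p_0+p}$ is at least the number of monomials in $B$ of weight at most $p$. Summing over $p$ gives (1). Part (2) follows from (1) and Lemma \ref{lem:comm}, because monomials with independent symbols are independent.
\end{proof}

By (2), $d(M)$ is independent of the basis, and it agrees with the definition in the Introduction.

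\begin{corollary}\label{cor:inv}
The dimension is unchanged by shifts, and by twisting with $\exp(\ad Y)$ for $Y\in\LL_{>0}$.
\end{corollary}
\begin{proof}
The automorphism $\exp(\ad Y)$ preserves good filtrations. For the shift by $\lambda$, use a basis of eigenvectors of $\ad\lambda$, with eigenvalues $c_b$. Adding constants to basis vectors does not affect freeness. The number $\iota(B)$ changes by $\sum_b(\eta(j_b)-\eta(j_b+c_b))$. This sum vanishes, since the multiset of pairs $(j_b,c_b)$ is stable under negation and $\eta(-x)=1-\eta(x)$.
\end{proof}

\section{Integrable modules and localization}\label{sec:loc}

This section provides the operations that replace the choice of an eigenvector.

\subsection{Localization}
A \emph{pair} $(\fa,\chi)$ consists of an open graded subalgebra $\fa\subset\LL_{>0}$ and a continuous character $\chi$ of $\fa$. A module is \emph{integrable} for the pair if every vector lies in a finite dimensional $\fa$-submodule on which all $X-\chi(X)$ are nilpotent. A nonzero integrable module contains an eigenvector.

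Conversely, a module generated by an eigenvector $v$ is integrable. Indeed $(X-\chi(X))uv=[X,u]v$, so $X-\chi(X)$ strictly lowers the good filtration defined by $v$. For a character $\psi$ we write $M_\psi=M\otimes\C_{-\psi}$.

Let $y\in\LL_j$ with $j>0$, let $c\in\C$, and put $z=y-c$. On $M[z^{-1}]=\C[z^{\pm1}]\otimes_{\C[z]}M$ define
\begin{equation}\label{eq:loc}
X\cdot f(z)m=\sum_{l\geq0}\frac{f^{(l)}(z)}{l!}\,\bigl((-\ad y)^lX\bigr)m ,
\end{equation}
where brackets are computed by \eqref{eq:comm}. The sum is finite by smoothness. The Leibniz rule shows that this is a well defined module structure. We obtain an exact sequence of modules
\[
0\to\Gamma^0M\to M\to M[z^{-1}]\to\Gamma^1M\to0,
\]
and $z$ is locally nilpotent on $\Gamma^0M$ and $\Gamma^1M$.

\begin{lemma}\label{lem:loc}
With this notation the following hold.
\begin{enumerate}
\item $d(\Gamma^0M)\leq d(M)$ and $d(\Gamma^1M)\leq d(M)$.
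\item Let $\fb\subset\LL_{\geq0}$ be an open subalgebra containing $y$, with a character $\psi$ such that $\psi(y)=c$. If $H^i(\fb,M_\psi)\neq0$, then $H^i(\fb,(\Gamma^0M)_\psi)\neq0$ or $H^{i-1}(\fb,(\Gamma^1M)_\psi)\neq0$.
\item Suppose that $M$ is integrable for $(\fa,\chi)$, that $y\notin\fa$ and that $[y,\fa]\subset\ker\chi$. Let $\chi_c$ extend $\chi$ by $y\mapsto c$. Then $\Gamma^0M$ and $\Gamma^1M$ are integrable for $(\fa+\C y,\chi_c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Only $M'=\Gamma^1M$ needs an argument. We may assume that $M$ is finitely generated and that $z$ is injective on it. Take a good filtration of $M$, and let $M'_p$ be the image of $\sum_{i\geq1}z^{-i}M_{p-ij}$. Since $\ad y$ lowers weights by $j$, formula \eqref{eq:loc} shows that this is a filtration of $M'$.

We have $zM_{p-r}\subset M_p$. Let $E_p$ be a complement. Then
\[
z^{-i}M_{p-ij}\subset z^{-i}E_{p-ij}+z^{-(i-1)}M_{p-(i-1)j},
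\]
so $M'_p$ is spanned by the spaces $z^{-i}E_{p-ij}$. As $\dim E_p=\dim M_p-\dim M_{p-r}$, we get
\[
H_{M'}\leq H_M\cdot\frac{q^j(1-q^r)}{1-q^j}=O(H_M).
\]
Now apply Lemma \ref{lem:comm} and Proposition \ref{prop:dim}.

(2) On the cochain complex of $M[z^{-1}]_\psi$, the element $y$ acts as $z$ plus a commuting locally nilpotent operator. This action is invertible and homotopic to zero, so the complex is acyclic. The claim follows from the long exact sequences.

(3) Let $E\subset M$ be a finite dimensional $\fa$-submodule, with a flag lowered by all $X-\chi(X)$. For $X\in\fa$ and $l\geq1$ we have $(\ad y)^lX\in\ker\chi$. By \eqref{eq:loc}, the operators $X-\chi(X)$ lower the induced flag of $\C[z^{\pm1}]E$. So $M[z^{-1}]$ is integrable for $(\fa,\chi)$. Finally, $y$ normalizes $\fa$, and $z$ is locally nilpotent on the two modules in question.
\end{proof}

\subsection{Two invariants of a pair}
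We use Dixmier's observation: if $y$ acts on a nonzero space of countable dimension, then $y-c$ fails to be bijective for some $c\in\C$. Otherwise the space would be a vector space over $\C(y)$, which has uncountable dimension. In particular:
\begin{enumerate}
\item[(D)] If $y$ is an endomorphism of a complex of countable dimension with $H^i\neq0$, then for some $c$ the homotopy kernel of $y-c$ has nonzero cohomology in degree $i$ or $i+1$.
\end{enumerate}

\begin{definition}
Let $\delta(\fa,\chi)$ be the infimum of $d(M)$ over the nonzero integrable modules. Let $\gamma(\fa,\chi)$ be the supremum of the $i$ such that $H^i(\fa,M_\chi)\neq0$ for some integrable module $M$.
\end{definition}

By Corollary \ref{cor:inv}, both invariants are preserved when a pair is transported by a shift or by $\exp(\ad Y)$, $Y\in\LL_{>0}$.

\begin{proposition}\label{prop:moves}
Let $(\fa,\chi)$ be a pair.
\begin{enumerate}
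\item If $(\fa,\chi)$ is the restriction of $(\fa',\chi')$, then $\delta(\fa',\chi')\geq\delta(\fa,\chi)$ and $\gamma(\fa',\chi')\leq\gamma(\fa,\chi)+\dim\fa'/\fa$.
\item If $y\notin\fa$ is homogeneous of positive degree and $[y,\fa]\subset\ker\chi$, then
\[
\delta(\fa,\chi)\geq\inf_c\delta(\fa+\C y,\chi_c),\qquad\gamma(\fa,\chi)\leq\sup_c\gamma(\fa+\C y,\chi_c)+1 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
The first inequality in (1) is clear. For the second, join $\fa$ to $\fa'$ by a chain of subalgebras, each an ideal of codimension one in the next, and use the Hochschild--Serre sequence.

In (2) it suffices to consider finitely generated integrable modules $M\neq0$. These have countable dimension. Choose $c$ such that $y-c$ is not bijective on $M$. Then $\Gamma^0M$ or $\Gamma^1M$ is nonzero, and Lemma \ref{lem:loc}(1),(3) gives the inequality for $\delta$.

Suppose next that $H^i(\fa,M_\chi)\neq0$. By (D), for some $c$ the cohomology $H^*(\fa+\C y,M_{\chi_c})$ is nonzero in degree $i$ or $i+1$. Apply Lemma \ref{lem:loc}(2),(3).
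\end{proof}

\section{The case of depth zero}\label{sec:zero}

In this section $\fl\subset\g$ is a Levi subalgebra stable under an element $\theta\in G$ of finite order, $\LL=\LL(\fl,\theta)$, and the level is $\kappa_\fl$. A module is \emph{graded} if it is graded by nonnegative rational numbers and $\LL_j$ lowers degrees by $j$.

Given a Borel subalgebra $\fh\oplus\fn$ of $\fl_0$, the shift by a small regular dominant element of $\fh$ gives a loop algebra $\LL'$ with
\begin{equation}\label{eq:perturb}
\LL'_{>0}=\fn\oplus\LL_{>0},\qquad\LL'_0=\fh,\qquad\LL'_{<0}=\fn^-\oplus\LL_{<0}.
\end{equation}
For $\mu\in\fh^*$ we write $L(\mu)$ for the simple highest weight module with respect to this decomposition.

\subsection{The dimension}

\begin{proposition}\label{prop:hw}
Assume that $V^k$ is irreducible and that $\fl_0=\fh$ is abelian. Then $d(L(\mu))\geq0$ for all $\mu$.
\end{proposition}
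\begin{proof}
Write $L=L(\mu)$, with highest weight vector $v$. Choose $r$ so small that $\LL_{<r}=\LL_{\leq0}$. On each graded piece of $L$, the good filtration is a rescaling of the PBW filtration. So $\gr L=\Sym(\LL_{<0})/I$ for an ideal $I$ which is homogeneous for both gradings. If $I$ has height $h$, Proposition \ref{prop:dim} gives
\[
d(L)=\tfrac12(\dim\fl-\dim\fh)-h .
\]

The graded dual $L^\vee$ is a simple lowest weight module, generated by the vector $v^*$ dual to $v$. Its PBW graded module is $\Sym(\bigoplus_{j>0}\LL_j)/I^\vee$. Since $L$ and $L^\vee$ have the same character, Lemma \ref{lem:comm} shows that $I^\vee$ also has height $h$. Fix a finite $p\leq h$, and regular sequences of length $p$ in $I$ and in $I^\vee$. We must show that $2p\leq\dim\fl-\dim\fh$.

Let $P=\bigoplus_j\LL_j$. It acts on $L\otimes L^\vee$ with trivial central term. Expand at $t=1$ by $t^j=(1+z)^j$, and let $P_m$ be the kernel of the resulting surjection $P\to\fl[z]/z^m$. We estimate the growth of the coinvariants
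\[
C_m=(L\otimes L^\vee)/P_m(L\otimes L^\vee)
\]
as a module over $P/P_m$.

\emph{Upper bound.} For the PBW filtration, $\gr(L\otimes L^\vee)=\Sym(P)/(\fh,I,I^\vee)$. So $C_m$ is generated by $v\otimes v^*$, and $\gr C_m$ is a quotient of $\Sym(P/P_m)/(\fh,I,I^\vee)$. We have $\bigcap_mP_m=0$. Hence, for large $m$, a basis of $\fh$ and the finitely many variables occurring in the two regular sequences remain linearly independent in $P/P_m$. It follows that
\[
\operatorname{GKdim}C_m\leq m\dim\fl-\dim\fh-2p .
\]

\emph{Lower bound.} Let $V$ be the vacuum module of $\fl((z))$ at level $\kappa_\fl$, with vacuum vector $v_0$. Let $P'=P[(t-1)^{-1}]$. It acts on $L$, $L^\vee$ and $V$ by expansion at $0$, $\infty$ and $1$ respectively. The three central terms add up to zero by the residue theorem.

Since $P'/P=\fl((z))/\fl[[z]]$, the module $V$ is induced from the trivial $P$-module. By Frobenius reciprocity, the $P$-invariant pairing on $L\otimes L^\vee$ extends to a $P'$-invariant form on $L\otimes L^\vee\otimes V$. This gives a $P$-linear map
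\[
\pi:L\otimes L^\vee\to V^*,\qquad\pi(v\otimes v^*)(v_0)=1 .
\]

By Lemma \ref{lem:levi}, $V$ is irreducible. Hence its graded dual is generated over $U(z\fl[z])$ by the functional dual to $v_0$. Comparing graded dimensions, it is free on that generator. So $V^*$ is the degree completion of $U(z\fl[z])$.

Put $\fn_m=z\fl[z]/z^m$. Then $\pi$ induces an $\fn_m$-linear map from $C_m$ to the degree completion of $U(\fn_m)$. It sends $v\otimes v^*$ to a series with constant term $1$, and such a series generates a free $U(\fn_m)$-module. Therefore
\[
\operatorname{GKdim}C_m\geq(m-1)\dim\fl .
\]
The two bounds give $2p\leq\dim\fl-\dim\fh$.
\end{proof}

\begin{corollary}\label{cor:graded}
Assume that $V^k$ is irreducible. A graded module $N$ generated by a nonzero vector of degree zero has $d(N)\geq0$.
\end{corollary}
\begin{proof}
Apply (R1) to a simple quotient of the $\fl_0$-module $N_0=N/\LL_{<0}N$. For a suitable decomposition \eqref{eq:perturb}, we get a nonzero functional $\varphi$ on $N$ which kills $\LL'_{<0}N$ and transforms under $\fh$ by a weight $\mu$. Choose $w\in N$ with $\varphi(w)=1$.

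Let $u\in U(\LL'_{<0})$ have degree $-p$, and let $u'\in U(\LL'_{>0})$ have degree $p'$. By the PBW theorem, $\varphi(u'uw)$ vanishes if $p'<p$. If $p'=p$, it is the Shapovalov pairing of $u'$ and $u$ at $\mu$.

Suppose that $\sum_pu_pw=0$, with $u_p\in U(\LL'_{<0})$ of degree $-p$. Then the nonzero $u_p$ with smallest $p$ lies in the radical of the Shapovalov pairing, so it kills the highest weight vector of $L(\mu)$. Thus every set which is free for that vector is free for $w$. By Propositions \ref{prop:dim}(2) and \ref{prop:hw} and Corollary \ref{cor:inv}, $d(N)\geq d(L(\mu))\geq0$.
\end{proof}

\subsection{The cohomology}

\begin{proposition}\label{prop:cdzero}
Assume that $k\notin\Q$. For every graded module $N$ we have $H^i(\LL_{>0},N)=0$ when $i\geq|W|+3\dim\g$.
\end{proposition}
\begin{proof}
We may assume that $N$ has countable dimension. Let $K=C^*(\LL_{>0},N)$, a complex of $\fl_0$-modules, and suppose that $H^i(K)\neq0$.

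\emph{Step 1: choice of a Borel subalgebra.} Let $f$ be the dimension of the flag variety of $\fl_0$. The homological Chevalley complex $C_*(\fn^0,\mathcal O\otimes U\fl_0)$ resolves the sheaf in (R2). So the hypercohomology of $C_*(\fn^0,\mathcal O\otimes K)$ is a nonzero direct sum of copies of $H^*(K)$. Hence this complex has a nonzero cohomology sheaf in some degree at least $i-f$.

Restrict to a translate $\mathbb A^f$ of the big cell on which that sheaf is nonzero, and trivialize the Borel subalgebras there. Up to a character of $\fh$, the cochain complex $C^*(\fn^0,\mathcal O\otimes K)$ is the chain complex with degrees raised by $f$. So it has nonzero cohomology in a degree at least $i$. Apply (D) successively to the $f$ coordinates and to a basis of $\fh$. Taking homotopy kernels for the coordinates yields a fiber, with degrees raised by $f$. We obtain a Borel subalgebra of $\fl_0$ and a weight $\mu$ such that, in the notation of \eqref{eq:perturb},
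\begin{equation}\label{eq:nonvan}
H^{i'}(\LL'_{\geq0},N_\mu)\neq0\quad\text{for some }i'\geq i-f .
\end{equation}

\emph{Step 2: localization.} The module $N$ is integrable for $(\LL_{>0},0)$. Apply Lemma \ref{lem:loc}(2),(3), with $c=0$, to the root vectors of $\fn$ in order of decreasing height. At the cost of lowering $i'$ by at most $\dim\fn$, we may replace $N$ in \eqref{eq:nonvan} by a module integrable for $(\LL'_{>0},0)$.

Choose a basis of $\fh$ whose elements have integer eigenvalues on $\fl$. For a basis element $x$, invert all the operators $x-\mu(x)-p$ with $p\in\Z$. The localization of $N$ is again a module integrable for $(\LL'_{>0},0)$, by the rule $Xg(x)=g(x-c)X$ for $[x,X]=cX$. It is acyclic, by the argument of Lemma \ref{lem:loc}(2). On the kernel and the cokernel of the localization map, $x$ is locally finite. Doing this for each $x$ in turn, and lowering $i'$ by at most $\dim\fh$, we may assume that $\fh$ is locally finite on $N$.

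\emph{Step 3: highest weight modules.} Every finitely generated submodule of $N$ now has a finite filtration by quotients of Verma modules. Apart from the identification of central elements, $\LL'$ is a sum of affine Kac--Moody algebras and a nondegenerate Heisenberg algebra \cite[Ch.~8]{Kac}. The affine factors have irrational levels. By (R3), Verma modules have finite length, and each linkage class has at most $|W|$ elements.

The dual Verma module containing $L(\nu)$ is cofree over $\LL'_{>0}$, so it has no higher cohomology. Its other composition factors are strictly lower in the same class. By induction along the class, $H^j(\LL'_{>0},L(\nu))=0$ for $j\geq|W|$. The same vanishing follows for $N$.

Hence $H^j(\LL'_{\geq0},N_\mu)=0$ for $j\geq|W|+\dim\fh$. Comparing with \eqref{eq:nonvan} gives $i<|W|+f+\dim\fn+2\dim\fh\leq|W|+3\dim\g$.
\end{proof}

\section{The case of arbitrary depth}\label{sec:gen}

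We now return to $\g$ at level $k$. We first show that every module leads to a vector of some irregular type. We then degenerate the module generated by such a vector to a graded one.

\subsection{Data}

\begin{definition}\label{def:datum}
A \emph{datum} $D=(\theta,\chi,s)$ consists of an element $\theta\in G$ of finite order, a rational number $s\geq0$, and a finite sum $\chi=\sum_{j>s}\chi_jt^{-j}$, where the $\chi_j\in\g_{-j}$ are commuting semisimple elements.

Let $\fl$ be the centralizer of the $\chi_j$, and put $\fm^s=\fl$. For $\rho>s$, let $\fm^\rho$ be the sum of the root spaces with $\ord\alpha(\chi)=\rho$, taken for a Cartan subalgebra containing the $\chi_j$. For a homogeneous $X\in\fm^\rho t^j$ put
\[
e(X)=j-\frac{\rho+s}2 .
\]
Let $\fj_>$ and $\fj_\geq$ be the closed spans of the elements with $e>0$ and $e\geq0$. We regard $\chi$ as the functional $Xt^j\mapsto(\chi_j,X)$ on $\LL(\g,\theta)$.

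When $s=0$, a \emph{vector of type $\chi$} is a nonzero $v$ such that $Xv=\chi(X)v$ for all $X\in\fj_>$.
\end{definition}

The sum $\bigoplus_{\rho'\leq\rho}\fm^{\rho'}$ is the centralizer of the $\chi_j$ with $j>\rho$. So the spaces $\fm^\rho$ are $\theta$-stable and mutually orthogonal. For $\rho>s$, the operator $\ad\chi_\rho$ is invertible on $\fm^\rho$.

Let $X\in\fm^\rho t^i$ and $Y\in\fm^{\rho'}t^j$. Using the identity $\chi([X,Y])=([\chi_{i+j},X],Y)$, we get two rules:
\begin{align}
&\text{each component of $[X,Y]$ has }e\geq e(X)+e(Y)+\tfrac12\bigl(\min(\rho,\rho')+s\bigr),\label{eq:r1}\\
&\chi([X,Y])=0\text{ unless }\rho=\rho'>s\text{ and }e(X)+e(Y)\leq-s .\label{eq:r2}
\end{align}
Thus $(\fj_>,\chi)$ is a pair. We write $\delta(D)$ and $\gamma(D)$ for its invariants. If $s>0$, the rules also give $[\fj_\geq,\fj_\geq]\subset\fj_>\cap\ker\chi$.

The exponents of $\chi$ have denominators bounded in terms of $\g$. Indeed, if $\chi_j\neq0$, then some basic invariant polynomial, say of degree $m$, is nonzero on $\chi_j$. Since $\theta$ is inner, $mj\in\Z$.

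\subsection{Reduction to $s=0$}
Call a datum \emph{$n$-bounded} if $s$ and all exponents of $\chi$ are at most $n$.

\begin{proposition}\label{prop:red}
There are an integer $N=N(\g)$ and a constant $C=C(\g,n)$ such that, for every $n$-bounded datum $D$ with $s>0$,
\[
\delta(D)\geq\inf\delta(D'),\qquad\gamma(D)\leq\sup\gamma(D')+C .
\]
Here $D'$ runs over the $n$-bounded data with $s'<s$ and $s'\in\frac1N\Z$.
\end{proposition}
\begin{proof}
We pass from $D$ to the data $D'$ by the moves of Proposition \ref{prop:moves}.

\emph{Step 1: extension.} Apply Proposition \ref{prop:moves}(2) at most $\dim\g$ times. This replaces $(\fj_>,\chi)$ by the pairs $(\fj_\geq,\varphi)$, where $\varphi$ extends $\chi$.

\emph{Step 2: gauge transformation.} Fix $\rho>s$, and take a homogeneous $Y\in\fm^\rho t^{(\rho-s)/2}$. It has positive degree and $e(Y)=-s$. By \eqref{eq:r1}, $\ad Y$ preserves $\fj_\geq$ and $\fj_>$, and it sends $\fj_\geq\cap\fm^{\rho'}t^j$ into $\fj_>$ for every $\rho'>s$.

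By \eqref{eq:r2}, the character $\varphi\circ\exp(\ad Y)$ still equals $\chi$ on $\fj_>$. On the part $e=0$ of $\fm^{\rho'}$, for $\rho'>s$, it differs from $\varphi$ by $X\mapsto\chi([Y,X])$. This difference is zero if $\rho'\neq\rho$. For $\rho'=\rho$ it can be any functional, because $\ad\chi_\rho$ is invertible on $\fm^\rho$.

Treating each $\rho$ in turn, we may assume that $\varphi=\chi+\psi t^{-s}$ with $\psi\in\fl_{-s}$.

\emph{Step 3: a small shift.} Let $\psi=\chi_s+\nu$ be the Jordan decomposition in $\fl$. By its uniqueness, both terms lie in $\fl_{-s}$. Put $\chi'=\chi+\chi_st^{-s}$, and let $\fl'$ be the centralizer of $\chi_s$ in $\fl$.

The graded Jacobson--Morozov theorem \cite{Vi} gives a semisimple $x\in\fl'_0$, with integer eigenvalues, such that $[x,\nu]=2\nu$. We take $x=0$ if $\nu=0$. For a small rational $\epsilon>0$ consider the datum
\[
D_1=(\theta_{\epsilon x},\chi',s-2\epsilon),
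\]
with function $e_1$. On a vector of $x$-weight $c$, the difference $e_1-e$ is $\epsilon(c+2)$ on $\fl'$, and $\epsilon(c+1)$ on its orthogonal complement. So $\fj_>(D_1)\subset\fj_\geq$ for small $\epsilon$.

The functional $\nu t^{-s}$ is supported on the vectors of $\fl't^s$ of weight $-2$, and these have $e_1=0$. Hence $\varphi$ restricts to $\chi'$ on $\fj_>(D_1)$.

\emph{Step 4: bounded denominators.} Write $D_1=(\theta_1,\chi',s_1)$. The element $\theta_1$ normalizes the Levi subgroup with Lie algebra $\fl'$, hence one of its maximal tori $T$ \cite[Theorem 7.5]{St}. Let $A$ be the identity component of $T^{\theta_1}$.

We have $T=A\cdot(1-\theta_1)T$, and the normalizer of $T$ is the product of $T$ and the finite Tits group. Therefore $\theta_1=\theta_0\exp(2\pi i\mu)$. Here $\mu$ is a rational cocharacter of $A$, and $\theta_0$ is a $T$-conjugate of an element of the Tits group. In particular $\theta_0$ centralizes $A$ and has bounded order.

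Consider the pairs $(\lambda,\sigma)$, with $\lambda$ a rational cocharacter of $A$ and $0\leq\sigma\leq s_1$, such that
\[
\fj_>\bigl((\theta_1)_\lambda,\chi',\sigma\bigr)\subset\fj_>(D_1).
\]
The pair $(0,s_1)$ is one of them. In a basis of joint eigenvectors for $\theta_0$ and $A$, the inclusion amounts to finitely many inequalities of the form
\[
\beta(\lambda+\mu)-\tfrac12\sigma\leq b\qquad\text{or}\qquad\beta(\lambda+\mu)-\sigma\leq b .
\]
The $\beta$ are restrictions to $A$ of roots, or zero. The constants $b$ have denominators bounded in terms of $\g$, since this is true of the exponents of $\chi'$ and since $\theta_0$ has bounded order.

Up to conjugacy there are finitely many possibilities for $A$. By Cramer's rule, the minimum $s'$ of $\sigma$ is attained and lies in $\frac1N\Z$, for an $N$ depending only on $\g$. Let $D'$ be a datum attaining it. Then $s'\leq s_1<s$, and the pair of $D'$ is a restriction of the pair of $D_1$.

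It remains to bound the codimensions in the two restrictions. For each subalgebra involved, the basis vectors outside it include all those of degree at most $0$ and none of degree greater than $n$. The value of $\iota$ on this set of vectors therefore lies between $0$ and $(n+2)\dim\g$. It is invariant under shifts, and the codimensions are differences of such values. Proposition \ref{prop:moves}(1) completes the proof.
\end{proof}

The pair $(\fk_n,0)$ comes from the datum $(1,0,n-1)$. Applying the Proposition at most $Nn+1$ times, we obtain:

\begin{corollary}\label{cor:red}
There is a constant $C'=C'(\g,n)$ such that $\delta(\fk_n,0)\geq\inf\delta(D)$ and $\gamma(\fk_n,0)\leq\sup\gamma(D)+C'$, where $D$ runs over the data with $s=0$.
\end{corollary}

\subsection{Degeneration}\label{ssec:degen}
Fix a datum with $s=0$, and put $\fm=\bigoplus_{\rho>0}\fm^\rho$. Let $M$ be generated by a vector $v$ of type $\chi$. Give the operator $X-\chi(X)$ the degree $-e(X)$, and let $F_pM$ be spanned by the products of degree at most $p$ applied to $v$.

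By \eqref{eq:r1} and \eqref{eq:r2}, commutators do not raise the degree. The operators of negative degree kill $v$. So the PBW theorem gives $F_pM=0$ for $p<0$. Thus $N=\gr^FM$ is nonnegatively graded, and it is generated by the nonzero class $\bar v$ of $v$.

Keeping the terms of top degree in the commutators, we find the following operators on $N$.
\begin{itemize}
\item The elements of $\LL(\fl,\theta)$ satisfy \eqref{eq:comm} at level $k(\,,)|_\fl$.
\item The loops with values in $\fm$ generate a Heisenberg algebra $\mathcal H$. For $X,Y\in\fm^\rho$ we have $[Xt^i,Yt^j]=\delta_{i+j,\rho}(\chi_\rho,[X,Y])$, and different $\rho$ commute. This form is nondegenerate, and it pairs the value $e$ with $-e$.
\item The commutators between $\LL(\fl,\theta)$ and $\mathcal H$ are given by the adjoint action.
\end{itemize}

For $Z\in\LL(\fl,\theta)$, let $Q(Z)$ be the normally ordered quadratic expression in $\mathcal H$ such that $[Q(Z),X]=[Z,X]$ for all $X\in\mathcal H$. This is the oscillator representation (cf.\ \cite{FeF}). After adding constants to $Q$ in degree zero, it satisfies \eqref{eq:comm} at level $-\frac12\tr_\fm(\ad\cdot\ad\cdot)$.

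Indeed, for $Z,Z'$ of degrees $i,-i$ with $i\geq0$, Wick's formula gives as central term $-\frac12$ times the trace of $\ad Z\ad Z'$ on the range $0\leq e\leq i$, with the endpoints counted with weight $\frac12$. By periodicity, this trace differs from $i\tr_\fm(\ad Z\ad Z')$ by a linear function of $[Z,Z']$.

It follows that the operators $J(Z)=Z-Q(Z)$ commute with $\mathcal H$. They make $N$ a graded $\LL(\fl,\theta)$-module of level
\[
k(\,,)|_\fl+\tfrac12\bigl(\mathrm{Kil}_\g|_\fl-\mathrm{Kil}_\fl\bigr)=\kappa_\fl .
\]

\begin{proposition}\label{prop:conductor}
If $V^k$ is irreducible, then $\delta(D)\geq a(\chi)/2$ for every datum $D$ with $s=0$.
\end{proposition}
\begin{proof}
The part $e=0$ of $\mathcal H$ is a finite dimensional symplectic space. Choose a Lagrangian subspace $\Lambda$ compatible with the decomposition into the $\fm^\rho$. By \eqref{eq:r1} and \eqref{eq:r2}, Proposition \ref{prop:moves}(2) applies successively to a homogeneous basis of $\Lambda$. So it suffices to bound $d(M)$ when the generator $v$ is also an eigenvector for $\Lambda$.

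Then $\bar v$ generates an irreducible Fock module $\mathcal F$ over $\mathcal H$. It has a basis of monomials in a set $B_\fm$, consisting of the basis vectors with $e<0$ and a basis of a complement to $\Lambda$ in the part $e=0$. Since $J$ commutes with $\mathcal H$, we have $N=\mathcal F\otimes N'$, where $N'$ is the $J$-module generated by $\bar v$.

By Corollary \ref{cor:graded}, $d(N')\geq0$. Take a good filtration of $N'$. Proposition \ref{prop:dim}(2) gives a set $B_\fl\subset\LL(\fl,\theta)_{\leq0}$ with $\iota(B_\fl)\geq0$, whose monomials are independent on the class of $\bar v$ in $\gr N'$.

An element $Z\in B_\fl$ acts on $N$ as $Q(Z)\otimes1+1\otimes J(Z)$. For the filtration $\mathcal F\otimes N'_p$, its leading term is $1\otimes J(Z)$. So the ordered monomials in $B=B_\fm\cup B_\fl$, with $B_\fm$ on the left, are independent on $\bar v$. They are homogeneous, and $\chi$ vanishes on $B$. Hence $B$ is free for $v\in M$.

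It remains to compute $\iota(B)$. The function $f(j)=\dim\fm^\rho_j$ is even and has period $1$. It also has period $\rho$, because $\ad\chi_\rho$ is invertible. Counting endpoints with weight $\frac12$, we get
\[
\sum_jf(j)\bigl(\eta(j-\rho/2)-\eta(j)\bigr)=\sum_{0\leq j\leq\rho/2}f(j)=\frac12\sum_{0\leq j\leq\rho}f(j)=\frac\rho2\dim\fm^\rho .
\]
Therefore
\[
\iota(B)=\iota(B_\fl)+\frac12\sum_{\rho>0}(1+\rho)\dim\fm^\rho\geq\frac{a(\chi)}2 .\qedhere
\]
\end{proof}

\begin{remark}
The bound is attained when $\theta=1$ and $\fl$ is a Cartan subalgebra. Let $\Lambda$ be spanned by positive root vectors, and induce $\chi$, extended by zero, from $\fj_>+\Lambda+\fl$. The induced module has a basis of monomials in the set $B$ above, with $B_\fl$ a basis of $\LL(\fl,1)_{<0}$. Its dimension is $\iota(B)=a(\chi)/2$.
\end{remark}

\begin{proposition}\label{prop:cdtype}
If $k\notin\Q$, then $\gamma(D)<|W|+3\dim\g$ for every datum $D$ with $s=0$.
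\end{proposition}
\begin{proof}
A finitely generated integrable module has a finite filtration whose quotients are generated by vectors of type $\chi$. So we may take $M$ and $N$ as above.

Filter $C^*(\fj_>,M_\chi)$ by using $F$ on $M$ and giving the dual of a basis vector $X$ the degree $e(X)>0$. This filtration is exhaustive and bounded below, and by \eqref{eq:r1} the differential preserves it. The associated graded complex computes
\[
H^*\bigl(\LL(\fl,\theta)_{>0}\ltimes\mathcal H_{e>0},\,N\bigr),
\]
where $\mathcal H_{e>0}$ is abelian. It is enough to bound the degrees in which this is nonzero.

As $N$ is nonnegatively graded, it is the tensor product of its $\mathcal H_{e>0}$-invariants $N''$ with the polynomial ring on $\mathcal H_{e<0}$. By the Poincar\'e lemma, $H^*(\mathcal H_{e>0},N)=N''$, concentrated in degree zero.

For $Z$ of positive degree, every term of $Q(Z)$ has a factor with $e>0$, so $Q(Z)$ kills $N''$. The cohomology above is thus $H^*(\LL(\fl,\theta)_{>0},N'')$ for the action $J$. Proposition \ref{prop:cdzero} applies to it.
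\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $V^k$ is irreducible. A nonzero smooth module contains a nonzero vector killed by some $\fk_n$, and this vector generates a module integrable for $(\fk_n,0)$. By Corollary \ref{cor:red} and Proposition \ref{prop:conductor}, $\delta(\fk_n,0)\geq0$. This is the required inequality. Statement (2) is Proposition \ref{prop:conductor}, applied to the submodule generated by the given vector.

For (1), take $\theta=1$ and a good filtration with $r=n$, and put $h=n\dim\g$. If $d(M)=0$, then $H_M\leq C(1-q)^hH_S$ near $q=1$, for some constant $C$.

Each nonzero subquotient of $M$ has a free set omitting at most $h$ of the variables of $S$. By Proposition \ref{prop:dim}(1), its Hilbert series for the induced filtration is at least $(1+o(1))(1-q)^hH_S$. These series are additive along a chain of submodules. So the length of $M$ is at most $C$.

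Conversely, let $I$ be a nonzero proper submodule of $V^k$, and take $r=1$. The annihilator of $\gr(V^k/I)$ strictly contains the prime ideal generated by $\LL_0=\g$. Its height therefore exceeds $\iota_1=\dim\g$, and $d(V^k/I)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The vanishing statement says that $\gamma(\fk_n,0)$ is bounded in terms of $\g$ and $n$. It follows from Corollary \ref{cor:red} and Proposition \ref{prop:cdtype}.

Induction from locally nilpotent smooth $\fk_n$-modules to $\mathcal A_n$ is exact, and it is left adjoint to restriction. Hence $\operatorname{Ext}^i_{\mathcal A_n}(\mathbb V_n,M)=H^i(\fk_n,M)$. These functors commute with direct sums and vanish for $i>C$. So $R\operatorname{Hom}(\mathbb V_n,-)$ is computed by any complex of acyclic objects, and every complex is quasi-isomorphic to such a complex \cite[Tag 07K7]{Sta}. It follows that $R\operatorname{Hom}(\mathbb V_n,-)$ commutes with direct sums, that is, $\mathbb V_n$ is compact.

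Finally, let $K$ be a complex with a nonzero cohomology class. A cocycle representing it spans a finite dimensional $\fk_n$-module $E$ of cocycles. This gives a nonzero morphism in $D(\mathcal A_n)$ from the module induced from $E$ to a shift of $K$. That induced module is an iterated extension of copies of $\mathbb V_n$. Hence $R\operatorname{Hom}(\mathbb V_n,K)\neq0$, and $\mathbb V_n$ is a generator.
\end{proof}

\end{document}
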